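# Delocalization of two-dimensional random band matrices for $W\ge C\sqrt{\log N}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all bulk eigenvectors of the two-dimensional Gaussian block band matrix are delocalized as soon as $W\ge C\sqrt{\log N}$. This covers the whole conjectured range $W\gg\sqrt{\log N}$ and gives the predicted lower bound $\exp(cW^2)$ on the localization length. The best previous condition was $W\ge(\log N)^{1+\varepsilon}$, whose exponent is sharp for the uniform local law. We avoid the local law by revealing the matrix with a covariance controlled by its own resolvent.

## 1. Introduction

Let $W\ge1$ and $L\ge3$ be integers. Put $n=W^2$, $N=nL^2$ and $\mathbb T=(\mathbb Z/L\mathbb Z)^2$, with graph distance $|a-b|$. Write $\mathbb C^N=\bigoplus_{a\in\mathbb T}\mathbb C^n$, let $\Pi_a$ be the projection onto block $a$, and set
$$S_{ab}=\tfrac15\mathbf 1(|a-b|\le1).$$
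The Hermitian matrix $H$ has independent centered Gaussian entries, real on the diagonal and circular complex above it, with $\mathbb E|H_{ij}|^2=S_{ab}/n$ for $i$ in block $a$ and $j$ in block $b$. This is the model of [1, 2]. Given $\kappa>0$, a *bulk eigenvector* is a unit eigenvector with eigenvalue in $[-2+\kappa,2-\kappa]$.

### Previous results

Bulk eigenvectors are conjectured to be delocalized when $W\gg\sqrt{\log N}$; see [1, 2, 3].

* Dubova, Yang, Yau and Yin [1], building on Yau and Yin [4], proved $\|\psi\|_\infty^2\le N^{-1+\nu}$ with high probability when $W\ge N^{\mathfrak c}$.
* Lai and Yang [2] proved delocalization when $W\ge(\log N)^{1+\varepsilon}$, with a power of $\log N$ in place of $N^\nu$. This gives the lower bound $\exp(W^{1-\varepsilon})$ on the localization length and is, to my knowledge, the best previous result. They also proved that the uniform entrywise local law *fails* for $(\log N)^{1/2}\lesssim W\le(\log N)^{1-\varepsilon}$.

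### New results

**Theorem 1.** For $\kappa,\nu\in(0,1)$ there are $C_*,c_*>0$ such that the following holds if $W^2\ge C_*\log L$. With probability at least $1-e^{-c_*W^2}$, every bulk eigenvector satisfies
$$\max_{a\in\mathbb T}|\Pi_a\psi|^2\le C_*L^{-2+\nu}.$$

**Theorem 2.** For $\kappa,\nu\in(0,1)$ and $D>0$ there is $C>0$ such that, if $W\ge C\sqrt{\log N}$, then
$$\mathbb P\big(\|\psi\|_\infty^2\le N^{-1+\nu}\text{ for every bulk eigenvector }\psi\big)\ge1-N^{-D}.$$

Theorem 2 is the delocalization theorem of [1] with the hypothesis $W\ge N^{\mathfrak c}$ replaced by the conjectured one. In the terminology of [2], the localization length is at least $\exp(cW^2)$. We make no claim about quantum unique ergodicity or eigenvalue statistics. In the range covered by [2], the sup-norm bound proved there is sharper than ours.

*Proof of Theorem 2 from Theorem 1.* We use block unitary invariance, as in [2]. The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in the entries. Let $V$ be block diagonal with independent Haar blocks, independent of $H$. Then $VHV^*$ has the law of $H$, and its eigenvectors are the $V\psi$. For $i$ in block $a$,
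$$\mathbb P\big(|(V\psi)_i|^2>t|\Pi_a\psi|^2/n\,\big|\,H\big)\le(1-t/n)_+^{n-1}\le e^{-t/2}.$$
Take $t=2(D+3)\log N$, sum over the $N^2$ pairs $(i,\psi)$, and apply Theorem 1. Since $N\ge W^2$ is large when $C$ is, the constants and the logarithm are absorbed in $N^\nu$. ∎

### Method

We reveal $H$ continuously in time, following the flow method of [1, 4, 5, 6]. As in [2], we use norms of resolvent blocks instead of higher loops. There are three new ingredients.

1. The covariance of the revealed noise is chosen by feedback, in the spirit of stochastic localization [7]. In the resulting moving frame, the imaginary part of the resolvent stays almost scalar on subspaces of dimension comparable to $n$. The fluctuations that destroy the local law are absorbed by the frame, whose condition number is at most a small power of $L$.
2. The self-energy solves a random Dyson equation exactly. This removes the drift caused by fluctuations of block traces.
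3. The two-resolvent kernel is the conductance matrix of a unitary scattering matrix, as in the Landauer–Büttiker picture [8]. Unitarity turns every error into a commutator. Its cost is $O(1/n)$ per scale relative to a Dirichlet form, and there are $O(\log L)$ scales.

Apart from standard stochastic calculus, the only outside input is the Gaussian bound for lazy simple random walk.

## 2. Preliminaries

### Conventions

For a matrix $M$ on $\mathbb C^N$, write $M_{ab}=\Pi_aM\Pi_b$, $\langle M\rangle_a=n^{-1}\operatorname{Tr}M_{aa}$, $\operatorname{Im}M=(M-M^*)/2i$ and $\{M,M'\}=MM'+M'M$. The operator norm is $\|M\|$, and $|v|$ is the Euclidean norm on $\mathbb C^N$.

A *kernel* is a $\mathbb T\times\mathbb T$ matrix, and $\|K\|_{\rm row}$ is its largest absolute row sum. A function $f$ on $\mathbb T$ acts on $\mathbb C^N$ as $\sum_af_a\Pi_a$, and $\hat f$ is the corresponding diagonal kernel. Functions are multiplied pointwise. The inner product and norm of $\ell^2(\mathbb T)$ are $(f,g)$ and $\|f\|$.

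We choose, in this order, a large integer $p\ge20$, a small $\varepsilon\le\min(\nu/8,1/32)$, a large integer $k$, and finally $C_*$. Put $\delta=\varepsilon^{1/10}$. Constants may change from line to line, with the following dependence:

* $C_0$ is absolute;
* $C,c$ may depend on $\kappa,p$, **but not on $\varepsilon,k$**;
* $C_k,c_k$ may depend on $\kappa,p,\varepsilon,k$.

Since $n\ge C_*\log L$, the quantities $C_kn^{-1/2}$ and $C_k(\log L)/n$ can be made as small as we wish. An event is *negligible* if its probability is at most $C_ke^{-c_kn}$. We discard at most $C_kL^{10}$ negligible events in total. Their union has probability at most $e^{-c_*n}$.

### The diffusion kernel

For $0\le u\le u_*:=2\log L$, let
$$\tau=e^{-u},\qquad \ell=\tau^{-1/2}\in[1,L],\qquad w_{ab}=1+|a-b|/\ell,$$
$$|f|_{u,b}=\sum_aw_{ab}^5|f_a|,\qquad \|K\|_u=\max_b\max\big(|K_{\cdot b}|_{u,b},\,|K_{b\cdot}|_{u,b}\big).$$
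These norms decrease in $u$. The kernel norm is submultiplicative, and $|Kf|_{u,b}\le\|K\|_u|f|_{u,b}$. Define
$$P^0=P^0_u=\tau\big(1-(1-\tau)S\big)^{-1},\qquad \mathcal E(f)=\tfrac12\sum_{a,b}(SP^0)_{ab}|f_a-f_b|^2\le2\|f\|^2.$$
The kernel $P^0$ is symmetric and stochastic, and $\frac d{du}P^0=P^0SP^0-P^0$.

**Lemma 3.**

(a) $\sum_aw_{ab}^6P^0_{ab}\le C_0$ and $\sum_a(P^0_{ab})^2\le C_0\tau$.

(b) If $s\le u$ and $\Theta=SP_u^0$, then for every kernel $K$,
$$\|\Theta K\|_u\le C_0\max_b\Big|\sum_aK_{ab}\Big|+C_0e^{-(u-s)/2}\|K\|_s.$$

(c) For every kernel $K$, $\ \sum_{a,b}|K_{ab}||f_a-f_b|^2\le C_0\|K\|_u\,\mathcal E(f)$.

*Proof.* For $j\ge1$, the $j$-step kernel of the lazy walk on $\mathbb Z^2$ is at most $C_0j^{-1}e^{-|x|^2/C_0j}$, and its discrete gradient is at most $C_0j^{-3/2}e^{-|x|^2/C_0j}$ [9, Theorem 5.1].

(a) The first bound follows from $P^0=\sum_{j\ge0}\tau(1-\tau)^jS^j$. At frequency $q\in[-\pi,\pi]^2$, the symbol of $P^0$ is comparable to $\tau/(\tau+|q|^2)$. Plancherel and $\tau\ge L^{-2}$ give the second bound.

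(b) Let $g_j$ be the periodization of the Gaussian bound, with a larger constant. Then
$$|S^j_{ax}-S^j_{ab}|\le\min(1,|x-b|/\sqrt j)\,\big(g_j(a,x)+g_j(a,b)\big).$$
Put $\chi_{xb}=\min(1,|x-b|/\ell_u)$ and $\Theta'=\sum_{j\ge1}\tau(1-\tau)^{j-1}(1+\ell_u/\sqrt j)g_j$. Then $\|\Theta'\|_u\le C_0$ and
$$|(\Theta K)_{ab}|\le\Theta_{ab}\Big|\sum_xK_{xb}\Big|+\sum_x(\Theta'_{ax}+\Theta'_{ab})\chi_{xb}|K_{xb}|.$$
Conclude using $\chi\,w(u)^5\le C_0e^{-(u-s)/2}w(s)^5$.

(c) Partition $\mathbb T$ into a grid of rectangles $\square$ with sides comparable to $\ell$, and let $\bar f$ be the average of $f$ on each. By Poincaré's inequality,
$$\mathcal Q(f):=\|f-\bar f\|^2+\ell^2\sum_{\square\sim\square'}|\bar f_\square-\bar f_{\square'}|^2\le C_0\min\big(\|f\|^2,\ell^2\|\nabla f\|^2\big).$$
The symbol of $\mathcal E$ is comparable to $\min(1,\ell^2|q|^2)$. Splitting $f$ at frequency $1/\ell$ therefore gives $\mathcal Q\le C_0\mathcal E$.

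The contribution of $f-\bar f$ to the sum in (c) is at most $C_0\|K\|_u\mathcal Q(f)$. The total mass of $|K|$ between two rectangles at grid offset $j$ is at most $C_0\ell^2\|K\|_u(1+|j|)^{-5}$. Telescoping gives $\ell^2\sum_\square|\bar f_\square-\bar f_{\square+j}|^2\le C_0|j|^2\mathcal Q(f)$. Finally, $\sum_{j\in\mathbb Z^2}(1+|j|)^{-3}<\infty$. ∎

### The envelope

Let $r_0=4^p$ and
$$\varphi(r)=\min\{(r_0/r)^{1/4},(r_0/r)^p\},\qquad \varphi_{ab}=\varphi\Big(\frac{1+|a-b|}{\ell}\Big),\qquad\bar\varphi=\min(1,\varphi).$$
Replacing $a$ by a neighbor changes $\varphi_{ab}$ by a factor of at most $2^p$. For $s\le u$ we have $\varphi_{ab}(s)\le e^{-(u-s)/8}\varphi_{ab}(u)$. Moreover,
$$\tau\sum_aw_{ab}^{10}\varphi_{ab}^q\le C\quad(1\le q\le6),\qquad \tau\sum_x\varphi_{ax}^q\varphi_{xb}^q\le C\bar\varphi_{ab}^q\quad(q=1,2).\tag{2.1}$$
The first bound follows by comparison with an integral. For the second, use Cauchy–Schwarz if $1+|a-b|\le r_0\ell$. Otherwise use that one of $|a-x|$, $|x-b|$ is at least $|a-b|/2$.

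### Martingale bounds

Martingales below are continuous and start at zero. For a complex martingale, $[M]$ means $[M,\bar M]$.

**Lemma 4.** Let $V$ and $\omega_a,\beta_a>0$ be deterministic.

(a) If $[M]\le V$, then $\mathbb P(\sup|M|>t)\le4e^{-t^2/4V}$.

(b) Suppose $M$ has at most $d$ rows and columns, and $[v^*Mv']\le V$ for all unit $v,v'$. Then $\sup\|M\|\le C_0\sqrt{dV}$ with probability at least $1-4e^{-d}$.

(c) On an interval of length at most $\Delta$, suppose that $d[M_a]\le\beta_a^2du$, and that $\sum_af_a\,dM_a$ has variance rate at most $V$ whenever $|f_a|\le\omega_a$. Then, with probability at least $1-4e^{-t^2/4V\Delta}$,
$$\sup\sum_a\omega_a|M_a|\le(1+\Delta)\sum_a\omega_a\beta_a+t.$$

*Proof.* Part (a) is the exponential martingale inequality. For (b), apply (a) on $1/4$-nets of the two unit spheres, each of size at most $9^{2d}$. For (c), apply Itô's formula to $\sum_a\omega_a(|M_a|^2+\beta_a^2)^{1/2}$. Its drift is at most $\sum_a\omega_a\beta_a$, and (a) bounds its martingale part. ∎

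## 3. The controlled flow

Fix $|E|\le2-\kappa$. Let $m=(-E+i\sqrt{4-E^2})/2$ and $\rho_0=\operatorname{Im}m\ge c$. Then $|m|=1$ and $m=(-E-m)^{-1}$.

### Construction

Split each block into $k$ coordinate subspaces of dimension at most $2n/k$, called *cells*, with projections $\Pi_I$. A *state* at time $u$ consists of a Hermitian matrix $h$ and a function $\sigma:\mathbb T\to\mathbb C$ such that
$$\gamma:=\operatorname{Im}\sigma>0,\qquad G:=(h-\tau\sigma)^{-1},\qquad\sigma=S\langle G\rangle.\tag{3.1}$$
Define
$$\rho=\langle\operatorname{Im}G\rangle,\qquad P_{ab}=\frac\tau n\|G_{ab}\|_{\rm HS}^2,\qquad Q_{ab}=\frac\tau n\operatorname{Tr}G_{ab}G_{ba}.$$
The resolvent identity gives the Ward identities
$$\operatorname{Im}G=\tau G\gamma G^*=\tau G^*\gamma G,\qquad\rho=P\gamma=P^{\mathsf T}\gamma,\qquad\gamma=S\rho.\tag{3.2}$$
The feedback is defined by
$$Y=\rho_0^{-1}\sum_I\Pi_I(\operatorname{Im}G)\Pi_I,\qquad Z=Y-\frac{\langle Y^2\rangle}{\langle Y\rangle},\qquad\alpha=\tfrac12+Z.$$
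These Hermitian matrices commute and preserve every cell. The centering of $Z$ ensures that
$$\langle Z\operatorname{Im}G\rangle=\rho_0\langle ZY\rangle=0.\tag{3.3}$$

Let $\Omega_u$ be a non-Hermitian matrix of independent complex Brownian motions, with variance rate $S_{ab}/n$ in block $(a,b)$. Starting from $h=-E$, $\sigma=m$, $B=1$, solve
$$dX=\sqrt\tau\,(\alpha^{1/2}d\Omega+d\Omega^*\alpha^{1/2}),\qquad dh=dX+\tfrac12\{Z,h\}\,du,\qquad dB=-\tfrac12ZB\,du,\tag{3.4}$$
with $\sigma$ continued according to (3.1). The $\sigma$-derivative of $\sigma-S\langle G\rangle$ is $1-SQ$. By the implicit function theorem, (3.4) is an SDE with smooth coefficients as long as $\gamma>0$, $\alpha>0$ and $1-SQ$ is invertible.

### The stopping time

For a unit vector $v$ in a cell of block $b$, define the profiles
$$\pi^v_a=\tau|\Pi_aGv|^2,\qquad\tilde\pi^v_a=\tau|\Pi_aG^*v|^2.$$
Let $Q^0=\tau m^2(1-(1-\tau)m^2S)^{-1}$. Let $T$ be the minimum of $u_*$ and the first time at which one of the following conditions fails.

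* **(B1)** $\|Y-1\|<\varepsilon$ and $\max_a|\rho_a/\rho_0-1|<\varepsilon^2$.
* **(B2)** $\sqrt k\,\|\Pi_I(G-mBB^*)\Pi_J\|<p\,\varphi_{ab}$ for all $a,b$ and all cells $I$ of $a$ and $J$ of $b$.
* **(B3)** $|\pi^v-P^0_{\cdot b}|_{u,b}<\delta$ and $|\tilde\pi^v-P^0_{\cdot b}|_{u,b}<\delta$ for all $b$ and all unit $v$ in a cell of $b$.
* **(B4)** $\|Q-Q^0\|_{\rm row}<\delta$.

All the left sides vanish at $u=0$. From now on, estimates are for $u\le T$, and martingales are stopped at $T$.

By (B1), $Z=Y-1+O(\varepsilon^2)$ and $\|Z\|\le2\varepsilon$. Thus $\Phi(s,u):=B_uB_s^{-1}$ preserves cells, and
$$\|\Phi(s,u)^{\pm1}\|\le e^{\varepsilon(u-s)}.\tag{3.5}$$
In particular $\|BB^*\|\le\ell^{4\varepsilon}\le\varphi_{aa}$. So (B2) gives
$$\pi^v_a,\ \tilde\pi^v_a,\ P_{ab}\le4p^2\tau\varphi_{ab}^2,\qquad\|G_{ab}\|\le C_k\varphi_{ab}.\tag{3.6}$$
The norm of a positive matrix is at most the sum of the norms of its diagonal blocks. Hence (B1) and (3.2) give
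$$\|\operatorname{Im}G_{aa}\|\le2k,\qquad\|G\Pi_a\|^2+\|\Pi_aG\|^2\le Ck/\tau,\qquad\|G\|\le C/\tau.\tag{3.7}$$
They also show that each profile has total mass $1+O(\varepsilon)$. The columns and rows of $P$ are averages of the $\pi^v$ and $\tilde\pi^v$ over an orthonormal basis, so $\|P-P^0\|_u\le\delta$.

By Cauchy–Schwarz, (3.6) and (2.1),
$$\sum_a(\pi_a^v-P^0_{ab})_+^2\le\delta^{1/2}\Big(\sum_a(\pi_a^v)^3\Big)^{1/2}\le C\delta^{1/2}\tau.$$
With Lemma 3(a), this gives the following bounds for small $\varepsilon$, with *absolute* constants:
$$\sum_a(\pi^v_a)^2\le C_0\tau,\qquad|\pi^v|_{u,b}\le C_0.\tag{3.8}$$
The same bounds hold for $\tilde\pi^v$.

For $t\in[0,1]$ we have $|1-tm^2/5|-4t/5\ge2\rho_0^2/5$. So $\|(1-tm^2S)^{-1}\|_{\rm row}\le C$ by diagonal dominance. Since $(1-SQ^0)^{-1}=(1-(1-\tau)m^2S)(1-m^2S)^{-1}$, condition (B4) yields
$$\|Q^0\|_{\rm row}\le C\tau,\qquad\|(1-SQ)^{-1}\|_{\rm row}\le C.\tag{3.9}$$
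Thus (B1)–(B4) keep the state away from the boundary of the domain of (3.4). Also, $h$ and $B$ solve linear equations with bounded coefficients. The flow therefore exists on $[0,T]$.

### Noise and the law of the matrix

For an Itô process $M$, let $\dot M$ denote its *noise coefficient*. It is obtained by replacing $d\Omega$ in the martingale part of $dM$ by an independent copy of $\Omega_1$. Let $\mathbb E_\circ$ be expectation over that copy, so that $dM\,dM'=\mathbb E_\circ(\dot M\dot M')\,du$. From (3.4),
$$\mathbb E_\circ\dot XM\dot X=\tau\big((1+Z)S\langle M\rangle+S\langle ZM\rangle\big),\tag{3.10}$$
$$\mathbb E_\circ|\operatorname{Tr}M\dot X|^2=\frac\tau n\sum_{a,b}S_{ab}\big(\|\alpha^{1/2}M_{ab}\|_{\rm HS}^2+\|M_{ab}\alpha^{1/2}\|_{\rm HS}^2\big)\le\frac{2\tau}n\sum_{a,b}S_{ab}\|M_{ab}\|_{\rm HS}^2.\tag{3.11}$$

**Lemma 5.** If $H'$ is a copy of $H$ independent of the flow, then $E+B_T^*(h_T+\sqrt{\tau_T}H')B_T$ has the law of $H$.

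*Proof.* The process $H_u=E+B^*hB$ satisfies $H_0=0$ and $dH_u=B^*dX\,B$. For a fixed Hermitian $M$, let
$$V_u=\frac\tau n\sum_{a,b}S_{ab}\|(BMB^*)_{ab}\|_{\rm HS}^2.$$
This is the conditional variance of $\sqrt\tau\operatorname{Tr}MB^*H'B$. Differentiating and comparing with (3.11) gives $dV=-d[\operatorname{Tr}MH_u]$. Hence $\exp(i\operatorname{Tr}MH_u-V_u/2)$ is a bounded martingale. Its expectation at $T$ is $e^{-V_0/2}=\mathbb Ee^{i\operatorname{Tr}MH}$. ∎

**Lemma 6.** We have
$$dG=-\tfrac12\{Z,G\}\,du+d\mathcal N+d\mathcal N'+R\,du,\qquad d\mathcal N=-G\,dX\,G,\tag{3.12}$$
where $\mathcal N'$ is a martingale and, for every matrix $M$,
$$\mathbb E_\circ|\operatorname{Tr}M\dot{\mathcal N}_{ab}|^2\le\frac{C_k}n\bar\varphi_{ab}^2\|M\|_{\rm HS}^2,\qquad\big(\mathbb E_\circ\|\dot{\mathcal N}'_{ab}\|^2\big)^{1/2}+\|R_{ab}\|\le\frac{C_k}n\bar\varphi_{ab}.\tag{3.13}$$
Each $\rho_a$ and $\gamma_a$ has drift $O(C_k/n)$ and variance rate $O(C_k/n^2)$.

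*Proof.* The first bound in (3.13) follows from (3.11), (3.6) and (2.1). Next,
$$d(G^{-1})=dX-\tau\,d\sigma+\big(\tfrac12\{Z,G^{-1}\}+\tau(1+Z)\sigma\big)du.$$
Put $d\xi=d\sigma+S\langle ZG\rangle du$ and $\dot{\mathcal N}'=\tau G\dot\xi G$. Itô's formula and (3.10) give
$$dG=-\tfrac12\{Z,G\}du+d\mathcal N+\tau G\,d\xi\,G+R'du,\qquad R'=\tau\,\mathbb E_\circ\big(\dot{\mathcal N}\dot\xi G+G\dot\xi\dot{\mathcal N}+G\dot\xi\dot{\mathcal N}'\big).$$
Applying $S\langle\cdot\rangle$ and using (3.1), we obtain
$$(1-SQ)\,d\xi=S\langle d\mathcal N+R'du\rangle.$$
The first bound in (3.13), with $M=\Pi_a/n$, and (3.9) imply $\mathbb E_\circ|\dot\xi_a|^2\le C_k/n^2$. Minkowski's inequality and (2.1) then give the bound on $\dot{\mathcal N}'$.

Testing against unit vectors and using Cauchy–Schwarz gives $\|\mathbb E_\circ\dot{\mathcal N}_{ab}\dot\xi_x\|\le C_kn^{-3/2}\bar\varphi_{ab}$. Hence $\|R'_{ab}\|\le C_k\bar\varphi_{ab}/n$ by (2.1). By (3.9), the drift of $\xi$ is $O(C_k/n)$, and the bound on $R$ follows.

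Finally, (3.3) gives $d\rho=\langle\operatorname{Im}(d\mathcal N+d\mathcal N'+R\,du)\rangle$, and $\gamma=S\rho$. ∎

In Sections 4–6 we show that, outside negligible events, (B1)–(B4) still hold at time $T$. By continuity, this implies $T=u_*$.

## 4. Operator norms: conditions (B1) and (B2)

Let $v,v'$ be unit vectors in cells of $a,b$, and put $r=(1+|a-b|)/\ell$. We claim that
$$\mathbb E_\circ|v^*\dot{\mathcal N}v'|^2\le\frac2{n\tau}\sum_{x,x'}S_{xx'}\tilde\pi^v_x\pi^{v'}_{x'}\le\frac{C_0}n\min\{1,\,p(r_0/r)^p\}^2.\tag{4.1}$$
The first inequality is (3.11), and (3.8) bounds the middle expression by $C_0/n$. For $r>r_0$, split the sum into three parts.

* Suppose $|x-a|\le2^p\ell$. Since $2^p+1\le r_0/2p$, we have $\varphi_{x'b}\le(1-\frac1{2p})^{-p}\varphi(r)\le2\varphi(r)$. Use (3.6) for $\pi^{v'}$ and sum $\tilde\pi^v$.
* The part $|x'-b|\le2^p\ell$ is symmetric.
* In the remaining part, one of $\varphi_{xa}$, $\varphi_{x'b}$ is at most $2^p\varphi(r)$. The other profile has mass at most $C_02^{-5p}$ there, by (3.8).

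Each part contributes at most $C_0p^2\varphi(r)^2/n$. This proves (4.1).

**Condition (B2).** By (3.12),
$$G_u-mB_uB_u^*=\int_0^u\Phi(s,u)\,(d\mathcal N+d\mathcal N'+R\,ds)\,\Phi(s,u)^*,$$
where $B_u$ is understood to stand outside the stochastic integral. Split time at the points $u_j=j/p$. On the $j$-th interval, apply Lemma 4(b) to each pair of cells in
$$\int_{u_j}^{\cdot}\Phi(u_j,s)^{-1}\,d\mathcal N\,\big(\Phi(u_j,s)^{-1}\big)^*,$$
and do the same for $\mathcal N'$. Write $t_j=u-u_j$, and let $r$ be evaluated at time $u$. By (4.1) and (3.5), outside negligible events the contribution of $\mathcal N$ to the left side of (B2) is at most
$$C_0p^{-1/2}\sum_{j:\,u_j\le u}e^{2\varepsilon t_j}\min\{1,\,p(r_0/r)^pe^{-pt_j/2}\}\le C_0\sqrt p\,\varphi(r).$$
For $r\ge r_0$ this is a geometric series. For $r<r_0$, use $\min(1,x)\le x^{1/(4p)}$ and $\sum_je^{-t_j/16}\le C_0p$.

By (3.13) and $\varphi_{ab}(s)\le e^{-(u-s)/8}\varphi_{ab}(u)$, the terms $\mathcal N'$ and $R$ contribute at most $C_kn^{-1/2}\varphi_{ab}$. **Fix $p$** so that $C_0\sqrt p\le p/2$. Then (B2) holds at $T$.

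**Condition (B1).** By Lemma 6, $\rho_a$ has total drift at most $C_ku_*/n$ and quadratic variation at most $C_ku_*/n^2\le C_k/n$. Lemma 4(a) gives the second inequality in (B1) outside a negligible event.

The first term of (3.12) contributes $-ZY=-(Y-1)+O(\varepsilon^2)$ to the drift of $Y$. Therefore
$$Y_u-1=O(\varepsilon^2)+\rho_0^{-1}\sum_I\int_0^ue^{-(u-s)}\,\Pi_I\operatorname{Im}(d\mathcal N+d\mathcal N'+R\,ds)\Pi_I.$$
Apply Lemma 4(b) on unit time intervals, using (4.1) and (3.13). Outside negligible events,
$$\|Y-1\|\le C\varepsilon^2+Ck^{-1/2}+C_kn^{-1/2}<\varepsilon.$$

## 5. An approximate conservation law

The following estimate prevents errors of size $\varepsilon$ or $\delta$ from accumulating over the $\log L$ scales.

**Proposition 7.** Fix deterministic $u_1\le u_*$ and $g,g'\in\mathbb R^{\mathbb T}$. Outside a negligible event, if $T\ge u_1$ then
$$|(g',(P-P^0)_{u_1}\,g)|\le C\varepsilon\|g\|\|g'\|.$$

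For $u\le u_1$, put $\lambda=e^{u-u_1}$, $\mu=\rho\gamma$ and
$$\Gamma=\big(1-(1-\lambda)SP\big)^{-1},\qquad A=\hat\rho\,\big(1-(1-\lambda)SP\big)\hat\gamma,$$
$$\mathcal J=\lambda\hat\gamma P\Gamma\hat\gamma=\lambda(\hat\gamma P\hat\gamma)A^{-1}\hat\mu.$$
The inverses exist by (5.1) below. We have $\mathcal J_0=\rho_0^2P^0_{u_1}$ and $\mathcal J_{u_1}=(\hat\gamma P\hat\gamma)_{u_1}$. By (B1), it suffices to show that $(g',\mathcal Jg)$ changes by $O(\varepsilon)\|g\|\|g'\|$.

### Step 1: coercivity

Let $\mathcal H$ be $\mathbb R^{\mathbb T}$ with the norm $\|f\|_{\mathcal H}^2=\lambda\|f\|^2+\mathcal E(f)$, and let $\mathcal H^*$ be its dual under $(\cdot,\cdot)$. These norms depend on $u$. They are used only to estimate coefficients at a given time and are never differentiated.

By (3.2), the nonnegative kernel $\hat\rho SP\hat\gamma$ has row and column sums $\mu$. Hence
$$(f,Af)=\lambda\sum_a\mu_af_a^2+\frac{1-\lambda}2\sum_{a,b}\rho_a(SP)_{ab}\gamma_b(f_a-f_b)^2\ge c\|f\|_{\mathcal H}^2.\tag{5.1}$$
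Here we used Lemma 3(c) with $K=S(P-P^0)$, the smallness of $\delta$, and $\mathcal E(f)\le2\|f\|^2$. Thus $\|A^{-1}\|_{\mathcal H^*\to\mathcal H}\le C$. The same holds with $P^{\mathsf T}$ in place of $P$.

### Step 2: the principal drift

Call the first two terms of (3.12) *principal*. Define
$$P^{\rm l}_{ab}=\frac\tau n\operatorname{Tr}\big(ZG_{ab}(G_{ab})^*\big),\qquad P^{\rm r}_{ab}=\frac\tau n\operatorname{Tr}\big(G_{ab}Z(G_{ab})^*\big).$$
By (3.2) and (3.3),
$$|P^{\rm l}_{ab}|,\ |P^{\rm r}_{ab}|\le2\varepsilon P_{ab},\qquad P^{\rm l}\gamma=(P^{\rm r})^{\mathsf T}\gamma=0.\tag{5.2}$$
For a fixed function $f$, the drift of $\tau GfG^*$ produced by $d\tau$ and the principal terms is, by (3.10),
$$-\tfrac12\{Z,\tau GfG^*\}+\tau G\big[(1+Z)(SPf-f)+SP^{\rm l}f\big]G^*.\tag{5.3}$$
Taking block traces gives the principal drift of $P$:
$$\partial P:=PSP-P-(1-PS)P^{\rm l}-P^{\rm r}(1-SP).$$
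Set $\partial\rho=\partial\gamma=0$ and $\partial\lambda=\lambda$, and extend $\partial$ by the rules of ordinary calculus. With $\Gamma'=(1-(1-\lambda)PS)^{-1}$, we have
$$\partial(P\Gamma)=\Gamma'(\partial P-\lambda PSP)\Gamma,\qquad P\Gamma=\Gamma'\big(P-(1-\lambda)PSP\big)\Gamma.$$
Therefore
$$\partial\mathcal J=-\lambda\,\hat\gamma\,\Gamma'\big[(1-PS)P^{\rm l}+P^{\rm r}(1-SP)\big]\Gamma\hat\gamma.$$

Define $f$ by $\gamma f=\lambda\Gamma(\gamma g)$, equivalently $Af=\lambda\mu g$. Define $f'$ in the same way from $P^{\mathsf T}$ and $g'$. Then
$$(g',\partial\mathcal J\,g)=-\lambda^{-1}\Big[\big((1-SP^{\mathsf T})(\gamma f'),P^{\rm l}(\gamma f)\big)+\big((P^{\rm r})^{\mathsf T}(\gamma f'),(1-SP)(\gamma f)\big)\Big].$$
By (5.1), $\|f\|\le C\|g\|$ and $\mathcal E(f)\le C\lambda\|g\|^2$. Hence
$$\|(1-SP)(\gamma f)\|=\lambda\|\gamma g-SP(\gamma f)\|\le C\lambda\|g\|.$$
By (5.2), $(P^{\rm l}(\gamma f))_a=\sum_bP^{\rm l}_{ab}\gamma_b(f_b-f_a)$. Cauchy–Schwarz and Lemma 3(c) then give $\|P^{\rm l}(\gamma f)\|\le C\varepsilon\lambda^{1/2}\|g\|$. The bounds for $f'$ are the same. Thus
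$$|(g',\partial\mathcal J\,g)|\le C\varepsilon\lambda^{1/2}\|g\|\|g'\|,\qquad\text{and}\qquad\int_0^{u_1}\lambda^{1/2}du\le2.\tag{5.4}$$

### Step 3: the remaining terms

Let $\mathcal H_1,\mathcal H_2$ be Hilbert norms on $\mathbb R^{\mathbb T}$. Call a kernel-valued process $K$ *bounded* from $\mathcal H_1$ to $\mathcal H_2$ if its norm is at most $C_k$. Call it *regular* if its drift differs from $\partial K$ by an operator of norm at most $C_k/n$ and, for all $f$,
$$\mathbb E_\circ\|\dot Kf\|_{\mathcal H_2}^2\le C_kn^{-2}\|f\|_{\mathcal H_1}^2,\qquad\mathbb E_\circ\|\dot K^{\mathsf T}f\|_{\mathcal H_1^*}^2\le C_kn^{-2}\|f\|_{\mathcal H_2^*}^2.$$
Products of bounded regular processes are regular. The inverse of a regular process is regular whenever that inverse is bounded. Both facts follow from Itô's formula, since by Cauchy–Schwarz each Itô correction has norm at most $C_kn^{-2}$.

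Define $\Lambda_S=\hat\mu-\hat\rho S\hat\rho$ and $\Lambda_P=\hat\mu-\hat\gamma P\hat\gamma$.

**Lemma 8.** $\Lambda_P$ is regular from $\mathcal H$ to $\mathcal H^*$.

*Proof.* In this proof $f,g$ are arbitrary fixed real functions. By (3.2), the matrix
$$U=1+2i\tau\gamma^{1/2}G\gamma^{1/2}$$
is unitary. With $F=UfU^*$ and $F^\circ=F-f$, direct expansion gives
$$4n\tau\,(g,\Lambda_Pf)=-\operatorname{Tr}gF^\circ.\tag{5.5}$$
Write the noise coefficient of $(dU)U^*$ as $\mathsf a+\mathsf a'$ and its drift as $\mathsf b+\mathsf b'$. Here $\mathsf a,\mathsf b$ come from $d\tau$ and the principal terms of $dG$, with $\gamma$ frozen. In (5.5), these terms account exactly for $\partial\Lambda_P$.

Since $G\gamma^{1/2}U^*=G^*\gamma^{1/2}$, we have
$$\mathsf a=-2i\tau\gamma^{1/2}G\dot XG^*\gamma^{1/2}.$$
From (3.11), Lemma 6 and (2.1),
$$\mathbb E_\circ|\operatorname{Tr}M\mathsf a_{ab}|^2\le\frac{C_k}n\tau^2\varphi_{ab}^2\|M\|_{\rm HS}^2,\qquad(\mathbb E_\circ\|\mathsf a'_{ab}\|^2)^{1/2}+\|\mathsf b'_{ab}\|\le\frac{C_k}n\tau\varphi_{ab}.\tag{5.6}$$
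Indeed, every term in $\mathsf a'$ or $\mathsf b'$ contains $\dot{\mathcal N}'$, $R$, or the noise or drift of $\gamma$. Covariations of $\gamma$ with $\mathcal N$ are bounded by testing against unit vectors, as in Lemma 6. Multiplication by $U$ or $U^*$ preserves the bounds (5.6), by (2.1). Note that $\mathsf a'$ also satisfies the first bound.

*The drift.* The matrix $\mathsf a$ is anti-Hermitian. With $\gamma$ in place of $f$, expression (5.3) equals $-\frac12\{Z,\operatorname{Im}G\}$, which is the principal drift of $\operatorname{Im}G$. So the principal drift of
$$UU^*-1=4\tau\gamma^{1/2}(\tau G\gamma G^*-\operatorname{Im}G)\gamma^{1/2}$$
vanishes. This means $\mathsf b+\mathsf b^*=\mathbb E_\circ\mathsf a^2$. Since $UU^*=1$ identically, $\mathsf a+\mathsf a'$ is also anti-Hermitian, and the same identity holds for $\mathsf a+\mathsf a'$ and $\mathsf b+\mathsf b'$.

Let $\mathsf b''$ be the anti-Hermitian part of $\mathsf b'$. It follows that the non-principal drift of $F$ is
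$$[\mathsf b'',F]+\tfrac12\mathbb E_\circ\big([\mathsf a,[\mathsf a',F]]+[\mathsf a',[\mathsf a,F]]+[\mathsf a',[\mathsf a',F]]\big).\tag{5.7}$$

Lemma 3(c), applied to the kernel $\tau\varphi_{ab}^2$, gives
$$\|F^\circ\|_{\rm HS}^2=\|[U,f]\|_{\rm HS}^2\le C_kn\tau\,\mathcal E(f).\tag{5.8}$$
Summing the first bound in (5.6) over matrix units gives $\mathbb E_\circ\|\mathsf a_{ab}M\|_{\rm HS}^2\le C_k\tau^2\varphi_{ab}^2\|M\|_{\rm HS}^2$. Minkowski's inequality and the Schur test for the kernel $\tau\varphi_{ab}$ then give $\mathbb E_\circ\|\mathsf aM\|_{\rm HS}^2\le C_k\|M\|_{\rm HS}^2$. Writing $[\mathsf a,F]=[\mathsf a,f]+[\mathsf a,F^\circ]$ and using Lemma 3(c) again, we obtain
$$\mathbb E_\circ\|[g,\mathsf a]\|_{\rm HS}^2\le C_kn\tau\,\mathcal E(g),\qquad\mathbb E_\circ\|[\mathsf a,F]\|_{\rm HS}^2\le C_kn\tau\,\mathcal E(f).$$
For $\mathsf a'$ and $\mathsf b''$, the same bounds hold with an extra factor $n^{-2}$.

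Now use the identities
$$\operatorname{Tr}g[M,F]=\operatorname{Tr}[g,M]F^\circ,\qquad\operatorname{Tr}g[M,[M',F]]=\operatorname{Tr}[g,M][M',F].$$
They show that the trace of (5.7) against $g$ is at most $C_k\tau\sqrt{\mathcal E(f)\mathcal E(g)}$ in absolute value. Dividing by $4n\tau$ gives the required drift bound.

*The noise.* By (5.5),
$$(g,\dot\Lambda_Pf)=-\frac1{4n\tau}\sum_{a,b}(g_a-g_b)\operatorname{Tr}\big((\mathsf a+\mathsf a')_{ab}F^\circ_{ba}\big).$$
Apply Cauchy–Schwarz with weights $\tau\varphi_{ab}^2$, and then Lemma 3(c), (5.6) and (5.8):
$$\mathbb E_\circ\|\dot\Lambda_Pf\|_{\mathcal H^*}^2\le\frac C{n^2\tau^2}\sum_{a,b}\frac{\mathbb E_\circ|\operatorname{Tr}(\mathsf a+\mathsf a')_{ab}F^\circ_{ba}|^2}{\tau\varphi_{ab}^2}\le\frac{C_k}{n^3\tau}\|F^\circ\|_{\rm HS}^2\le\frac{C_k}{n^2}\mathcal E(f).$$
Transposing $\Lambda_P$ replaces $U$ by $U^*$ in (5.5). The noise coefficient of $(dU^*)U$ is $-U^*(\mathsf a+\mathsf a')U$, which satisfies the same bounds. ∎

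### Step 4: conclusion

We have
$$A=\lambda\hat\mu+(1-\lambda)\big(\Lambda_S+\Lambda_P-\Lambda_S\hat\mu^{-1}\Lambda_P\big).$$
The factors have the following properties.

* The identity maps $\ell^2\to\mathcal H$ and $\mathcal H^*\to\ell^2$ are bounded. So is multiplication by $\lambda^{1/2}$, from $\mathcal H$ to $\ell^2$ and from $\ell^2$ to $\mathcal H^*$.
* The kernels $\hat\mu^{\pm1}$ are bounded and regular on $\ell^2$, by Lemma 6.
* We have $(g,\Lambda_Sf)=\frac12\sum_{a,b} S_{ab}\rho_a\rho_b(g_a-g_b)(f_a-f_b)$. Thus $\Lambda_S$ is bounded and regular from $\mathcal H$ to $\mathcal H^*$, by Lemma 6 and Lemma 3(c) with $K=S$.
* We have $(\Lambda_Pf)_a=\sum_b\gamma_aP_{ab}\gamma_b(f_a-f_b)$. Thus $\Lambda_P$ is bounded from $\mathcal H$ to $\ell^2$ by Lemma 3(c), and regular by Lemma 8.

Together with Lemma 8, these show that $A$ is regular from $\mathcal H$ to $\mathcal H^*$. By (5.1), $\lambda A^{-1}$ is bounded and regular on $\ell^2$. So is $\mathcal J=(\hat\mu-\Lambda_P)(\lambda A^{-1})\hat\mu$.

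For unit $g,g'$, the process $(g',\mathcal Jg)$ therefore has total non-principal drift at most $C_ku_*/n\le\varepsilon$. Its quadratic variation is at most $C_ku_*/n^2\le C_k/n$. Lemma 4(a) and (5.4) complete the proof of Proposition 7. ∎

## 6. Profiles and stability: conditions (B3) and (B4)

Let $\Delta$ be a large absolute constant, fixed below. The constants $C$ and $C_k$ may depend on $\Delta$, but $C_0$ does not. Consider a window $u\in[s,s+\Delta]$, where $s\in\{0,\Delta,2\Delta,\dots\}$. Within a window, the weighted norms at different times are comparable, and so are the envelopes.

### The profile equation

For a unit vector $v$ in a cell of $b$, put $v_u=(\Phi(s,u)^{-1})^*v$ and $\pi_a(u)=\tau|\Pi_aGv_u|^2$. The vector $v_u$ stays in the same cell, and $|v_u|=1+O(\varepsilon)$. Also
$$d(Gv_u)=-\tfrac12ZGv_u\,du+(d\mathcal N+d\mathcal N'+R\,du)v_u.$$
By (3.10), $\tau\mathbb E_\circ|\Pi_a\dot{\mathcal N}v_u|^2=(1+O(\varepsilon))(PS\pi)_a$. Using (3.6), (3.13) and (2.1), we get
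$$d\pi_a=\big((PS-1)\pi\big)_a\,du+O(\varepsilon\tau\varphi_{ab}^2)\,du+dM_a.$$
Here the implied constant does not depend on $k$, and
$$\dot M_a=2\tau\operatorname{Re}\big[(\Pi_aGv_u)^*(\dot{\mathcal N}+\dot{\mathcal N}')v_u\big],\qquad\mathbb E_\circ\dot M_a^2\le C_k\tau^2\varphi_{ab}^4/n.$$

To control all $v$ at once, we need a variance bound with explicit dependence on $k$. Let $f$ be real with $|f_a|\le Cw_{ab}^5$, and put $q=\tau G^*fGv_u$. Then $|fGv_u|^2\le C/\tau$ by (3.6) and (2.1). So (3.7) gives $|q|^2\le C/\tau$ and $|\Pi_xq|^2\le Ck$.

The $\mathcal N$-part of $\sum_af_a\dot M_a$ is $-2\operatorname{Re}(q^*\dot XGv_u)$. By (3.11) and (3.8), its variance is at most
$$\frac Cn\sum_{x,x'}S_{xx'}|\Pi_xq|^2\pi_{x'}\le\frac Cn\Big(\sum_x|\Pi_xq|^4\Big)^{1/2}\Big(\sum_x\pi_x^2\Big)^{1/2}\le\frac{C\sqrt k}n.$$
The $\mathcal N'$-part has variance at most $C_k/n^2$. Lemma 4(c) therefore gives $\sup_u|M|_{s,b}\le2\varepsilon$, except with probability $4\exp(-c\varepsilon^2n/\sqrt k)$.

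The unit sphere of a cell has a $1/4$-net of size at most $9^{4n/k}$. For large $k$, the union of the exceptional events over this net is negligible. Each real linear functional of $M$ is a Hermitian form in $v$, so the bound extends to all unit $v$ at the cost of a factor $2$. Thus, simultaneously for all $v$,
$$\pi(u)=\pi(s)+\int_s^u(PS-1)\pi+O(\varepsilon)\qquad\text{in }|\cdot|_{s,b}.\tag{6.1}$$
The same argument applies to $G^*$, with $P^{\mathsf T}$ in place of $P$. Averaging both statements over orthonormal bases gives
$$P_u=P_s+\int_s^u(PSP-P)+O(\varepsilon)\qquad\text{in }\|\cdot\|_s.\tag{6.2}$$

### Condition (B3)

Let $\mathfrak d(u)\le\delta$ be the maximum of the left sides in (B3). Put $\Xi=P-P^0$ and $e=\pi-P_{\cdot b}$. By (6.1) and (6.2), up to errors $O(\delta^2+\varepsilon)$, these satisfy the integral forms of the linear equations
$$\Xi'=P^0S\Xi+\Xi SP^0-\Xi,\qquad e'=(P^0S-1)e.$$
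Let $\vartheta=\exp(s-u)$ and $\Theta=SP_u^0$. The propagator of the second equation is
$$V=P^0_u(P^0_s)^{-1}=\vartheta+(1-\vartheta)\Theta,$$
and that of the first is $\Xi\mapsto\vartheta^{-1}V\Xi V$. By Gronwall's inequality,
$$\begin{aligned}e_u&=\vartheta e_s+(1-\vartheta)\Theta e_s+O(\delta^2+\varepsilon),\\ \Xi_u&=\vartheta\Xi_s+(1-\vartheta)(\Theta\Xi_s+\Xi_s\Theta)+\vartheta^{-1}(1-\vartheta)^2\Theta\Xi_s\Theta+O(\delta^2+\varepsilon).\end{aligned}\tag{6.3}$$
Every unit vector in a cell is of the form $v_u/|v_u|$. Hence, throughout the window,
$$\mathfrak d(u)\le C\mathfrak d(s)+C(\delta^2+\varepsilon).\tag{6.4}$$

Now take $u=s+\Delta$. The sum of $e_s$ and the row and column sums of $\Xi_s$ are $O(\varepsilon)$. Apply Lemma 3(b) to $\Xi_s$, to $\Xi_s^{\mathsf T}$, and to the kernel whose only nonzero column is $e_s$, placed at $b$. This bounds each of $\Theta\Xi_s$, $\Xi_s\Theta$ and $\Theta e_s$, in the norms at time $u$, by $C_0\vartheta^{1/2}\mathfrak d(s)+C\varepsilon$.

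For the remaining term, apply Proposition 7 at time $s$ to pairs of columns of $\Theta$. By Lemma 3(a), $|(\Theta\Xi_s\Theta)_{ab}|\le C\varepsilon\tau$. On the other hand, the absolute row and column sums of this kernel with weight $w^6$ are at most $C$, by Lemma 3(a), (3.6) and (2.1). Splitting at $w_{ab}=\varepsilon^{-1/8}$ gives
$$\|\Theta\Xi_s\Theta\|_u\le C\varepsilon\cdot\varepsilon^{-7/8}+C\varepsilon^{1/8}\le C\varepsilon^{1/8}.$$
Since $\delta^2\le\varepsilon^{1/8}$, (6.3) and its analogue for $G^*$ give
$$\mathfrak d(s+\Delta)\le C_0e^{-\Delta/2}\mathfrak d(s)+C\varepsilon^{1/8}.$$
**Fix $\Delta$** so that $C_0e^{-\Delta/2}\le\frac12$. Since $\mathfrak d(0)=0$, iteration and (6.4) give $\mathfrak d(u)\le C\varepsilon^{1/8}<\delta$ for all $u\le T$. So (B3) holds at $T$.

### Condition (B4)

Itô's formula, (3.10) and Lemma 6 give
$$dQ_{ab}=(QSQ-Q)_{ab}\,du+O(\varepsilon\tau\varphi_{ab}^2)\,du+dM_{ab},\qquad\mathbb E_\circ|\dot M_{ab}|^2\le C_k\tau^2\varphi_{ab}^4/n^2.$$
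The implied constant does not depend on $k$, because inserting $Z$ in the trace defining $Q_{ab}$ gives at most $2\varepsilon\sqrt{P_{ab}P_{ba}}$.

The kernel $Q^0$ solves the same equation without the last two terms. Subtract the two equations, use the integrating factor $e^u$, and apply Lemma 4(c) to each row on unit time intervals. By (3.9), outside negligible events,
$$\|Q_u-Q_u^0\|_{\rm row}\le C(\varepsilon+\delta^2)+C\int_0^ue^{-s}\|Q_s-Q_s^0\|_{\rm row}\,ds.$$
Gronwall's inequality bounds the left side by $C(\varepsilon+\delta^2)<\delta$.

We now fix $\varepsilon$, and then $k$, to meet the finitely many requirements above. We have proved that **$T=u_*$ outside the discarded negligible events.**

## 7. Proof of Theorem 1

Condition on a realization of the flow with $T=u_*$. In this section $h,\sigma,G,B,Q$ denote the values at time $u_*$, and $\tau=L^{-2}$. By Lemma 5, it remains to add $\sqrt\tau H'$ to $h$.

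Let $(H'_t)_{0\le t\le1}$ be a Hermitian Brownian motion with $H'_1=H'$. We use the random characteristics of [5]. For a small constant $\beta>0$, define
$$\mathcal G_t=(h+\sqrt\tau H'_t-\tau\zeta_t)^{-1},\qquad\zeta_0=\sigma+i\beta,\qquad d\zeta_t=-S\langle\mathcal G_t\rangle\,dt.$$
As long as $\operatorname{Im}\zeta_t>0$, Itô's formula gives $d\mathcal G=-\sqrt\tau\,\mathcal G\,dH'\,\mathcal G$.

**The initial margin.** The resolvent identity gives
$$\mathcal G_0=G+i\beta\tau G^2-\beta^2\tau^2G\mathcal G_0G.$$
By (3.7), $\|(\mathcal G_0-G)_{ab}\|\le C_k$ and
$$\zeta_0-S\langle\mathcal G_0\rangle=i\beta(\mathbf 1-SQ\mathbf 1)+O(C_k\beta^2).$$
By (B4), each entry of $\mathbf 1-SQ\mathbf 1$ is within $\delta$ of $(1-m^2)/(1-(1-\tau)m^2)$. The real part of this number is
$$\frac{(2-\tau)(1-\operatorname{Re}m^2)}{|1-(1-\tau)m^2|^2}\ge\frac{\rho_0^2}2.$$
Also $\operatorname{Im}\langle\mathcal G_0\rangle\ge0$. So we can choose $\beta,c_1\in(0,1)$, depending only on $\kappa,p,\varepsilon,k$, such that
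$$\operatorname{Im}\big(\zeta_0-tS\langle\mathcal G_0\rangle\big)\ge2c_1\quad(0\le t\le1),\qquad|\zeta_0-S\langle\mathcal G_0\rangle|\le1.\tag{7.1}$$

**The characteristic survives until $t=1$.** Split each block anew into $k'$ *pieces* of dimension at most $2n/k'$, with $k'$ chosen below. Let
$$\mathfrak m(t)=\sup_{t'\le t}\ \max_{\text{pieces }I,J}\|\Pi_I(\mathcal G_{t'}-\mathcal G_0)\Pi_J\|.$$
Since $|\langle\mathcal G_t-\mathcal G_0\rangle|\le\mathfrak m(t)$, (7.1) gives $\operatorname{Im}\zeta_t\ge c_1$ as long as $\mathfrak m(t)\le c_1$.

During that time, let $v$ be a unit vector in a piece of block $b$, and put $y_a=|\Pi_a\mathcal G_tv|^2$. By (3.6), the Ward identity for $\mathcal G_t$, and (3.7),
$$y_a\le C_k(\varphi_{ab}^2+1+k'\mathfrak m^2),\qquad\tau\sum_ay_a\le c_1^{-1}\operatorname{Im}v^*\mathcal G_tv\le C_k,$$
with constants independent of $k'$. Multiply the first bound by $\tau y_a$ and sum over $a$. Cauchy–Schwarz and (2.1) give $\tau\sum_ay_a^2\le C_k(1+k'\mathfrak m^2)$. The same holds for $\mathcal G_t^*$. Hence, for unit vectors $v,v'$ in pieces,
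$$d[v^*\mathcal Gv']\le C_kn^{-1}(1+k'\mathfrak m^2)\,dt.$$

Divide $[0,1]$ into $j_*$ equal intervals. Stop the process if $\sqrt{k'}\,\mathfrak m$ reaches $2^j$ during the $j$-th interval. By Lemma 4(b), outside negligible events, $\sqrt{k'}\,\mathfrak m$ increases by at most $C_k2^j/\sqrt{j_*}$ on that interval. Choose $j_*$ so that this is at most $2^{j-2}$, and then choose $k'$ so that $2^{j_*}\le c_1\sqrt{k'}$. Both depend only on $\kappa,p,\varepsilon,k$.

Since $2^{j-1}+2^{j-2}<2^j$, induction on $j$ shows that the process is never stopped. Thus $\mathfrak m(1)\le c_1$. By (7.1) and the Ward identity,
$$|\zeta_1|\le2,\qquad\|\Pi_a\mathcal G_1\|^2\le\frac{\|\operatorname{Im}(\mathcal G_1)_{aa}\|}{c_1\tau}\le\frac{C_k}\tau.\tag{7.2}$$

**Eigenvectors.** By Lemma 5, we may take $H=E+B^*(h+\sqrt\tau H')B$. Suppose that $H\psi=E'\psi$, with $|\psi|=1$ and $|E'-E|\le\tau$. Then
$$B\psi=\mathcal G_1\big((E'-E)(B^*)^{-1}\psi-\tau\zeta_1B\psi\big).$$
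The matrix $B$ commutes with $\Pi_a$, and $\|B^{\pm1}\|\le L^{2\varepsilon}$ by (3.5). Hence (7.2) gives
$$|\Pi_a\psi|^2\le C_kL^{8\varepsilon}\tau\le C_kL^{-2+\nu}.$$

The coupling depends on $E$, but the probability that this conclusion fails depends only on the law of $H$. A union bound over an $L^{-2}$-net of $[-2+\kappa,2-\kappa]$ completes the proof, once $C_*$ is large enough. ∎
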